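\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\supp}{supp}
\newcommand{\St}{\mathrm{St}}
\newcommand{\sD}{\mathscr D}
\newcommand{\sH}{\mathscr H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bC}{\mathbf C}
\newcommand{\df}{\mathfrak d}
\newcommand{\rel}[1]{[\![#1]\!]}

\begin{document}
\title{Gluing and locality of the analytic torsion on singular spaces}
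\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the gluing formula for the analytic torsion along a compact hypersurface of an arbitrary Riemannian manifold, assuming only that the $L^2$-cohomology is finite-dimensional. Product structure, discrete spectrum and heat expansions are not required. This settles a conjecture of Lesch. Singular cutting hypersurfaces are also treated. For finite open covers we obtain a Mayer--Vietoris formula which has no anomaly term, even for measurable metrics. It yields a Cheeger--M\"uller theorem with local correction terms for closed pseudomanifolds of any depth. In particular, for two unitary flat bundles of equal rank the ratio of the analytic torsions equals the ratio of the intersection torsions.

All results come from one integral formula for the failure of additivity of the torsion in an exact sequence of Hilbert complexes.
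\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theorem of Cheeger \cite{Che79} and M\"uller \cite{Mul78} identifies the analytic torsion of a unitary flat bundle over a closed manifold with its Reidemeister torsion. As a step towards singular manifolds, Lesch \cite{Les13}, building on Vishik \cite{Vis95}, proved the gluing formula
\begin{equation}\label{eq:Lesch}
\log\frac{T(X;F)}{T(X^-,Y;F)\,T(X^+;F)}=\log\tau(\sH)-\frac12\log 2\cdot\chi(Y;F).
\end{equation}
Here $X=X^-\cup_YX^+$ is a possibly incomplete Riemannian manifold and $F$ is a flat bundle with a Hermitian metric. The de Rham complex carries ideal boundary conditions, imposed separately on the two sides, and $\sH$ is the long exact cohomology sequence. Three hypotheses are made in \cite{Les13}:
\begin{enumerate}
\item[(a)] all structures are product near $Y$;
\item[(b)] the Laplacians have discrete spectrum and complete short time heat trace expansions;
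\item[(c)] $Y$ is compact, so that it avoids the singularities.
\end{enumerate}
Lesch deduced that a Cheeger--M\"uller theorem for a singular manifold reduces to one for a model of the singularity. He conjectured that this reduction holds without (a), and he expected that relative determinants would allow one to weaken (b). Our first result removes both hypotheses.

\begin{theorem}\label{t:A}
Let $Y$ be compact and let the metrics on $X$ and $F$ be smooth but otherwise arbitrary. Suppose that the cohomology of the given ideal boundary condition on $X$ is finite-dimensional. Then the left hand side of \eqref{eq:Lesch} exists as a relative $\zeta$-regularized torsion, and
\[
\log\frac{T(X;F)}{T(X^-,Y;F)\,T(X^+;F)}=\log\tau(\sH)-\frac12\log 2\cdot\chi(Y;F)+\rk F\int_YB(\nabla^{TX^+}).
\]
\end{theorem}

Here $B(\nabla^{TX^+})$ is the local boundary density of Br\"uning and Ma \cite[(1.19)]{BrMa06}, which vanishes for product metrics. The remaining hypothesis is the one under which $\sH$ consists of finite-dimensional spaces.

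To obtain the conjecture, let $X^+$ be the model of the singularity and let $X^-$ be the compact remainder. For every combinatorial torsion $\tau$ obeying Milnor's additivity, Theorem \ref{t:A} expresses $\log(T/\tau)(X)-\log(T/\tau)(X^+)$ by explicit terms on $Y$ and by $\log(T/\tau)(X^-,Y)$. The latter is known from \cite{BrMa13}.

We also address (c). If $Y$ is singular, the difference between the relative torsion and $\log\tau(\sH)$ still depends only on the germ of the data along $Y$, and \eqref{eq:Lesch} holds when the germ is a product (Theorem \ref{t:glue}).

If the pieces are allowed to overlap, the anomaly disappears altogether, and no regularity of their boundaries enters. Write $\zeta_T(s)=\frac12\sum_j(-1)^jj\,\zeta(\Delta_j;s)$, so that $\log T=\zeta_T'(0)$. For a cover $U_1,\dots,U_n$ of $X$ put $U_I=\bigcap_{k\in I}U_k$ and $U_\emptyset=X$.

\begin{theorem}\label{t:B}
Let $U_1,\dots,U_n$ be an open cover of $X$ with a subordinate Lipschitz partition of unity. The metrics on $X$ and $F$ may be measurable. Suppose that the Laplacians of the maximal de Rham complexes of all $U_I$ have resolvents in some Schatten class. Then $\sum_I(-1)^{|I|}\zeta_T(U_I;s)$ is an entire function, and its derivative at $0$ is $-\log\tau(\cE)$, where $\cE$ is the augmented Mayer--Vietoris spectral sequence. Thus, whenever the individual torsions exist,
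\[
\log T(X;F)=\sum_{I\ne\emptyset}(-1)^{|I|-1}\log T(U_I;F)-\log\tau(\cE).
\]
\end{theorem}

We apply this to the cover of a pseudomanifold by open stars. The combinatorial torsion which appears is a version of Dar's intersection R-torsion \cite{Dar87}; it is defined in Section \ref{s:CM}.

\begin{theorem}\label{t:C}
Let $X$ be the regular part of a closed pseudomanifold $|K|$, with a measurable metric uniformly equivalent to a piecewise flat one, and impose the maximal ideal boundary condition. Let $F_1,F_2$ be unitary flat bundles of equal rank over $|K|$. Then $\zeta_T(X,F_1;s)-\zeta_T(X,F_2;s)$ is entire, and the ratio of analytic torsions which it defines satisfies
\[
\frac{T(X;F_1)}{T(X;F_2)}=\frac{\tau(X;F_1)}{\tau(X;F_2)}.
\]
\end{theorem}

There is no Witt condition, and no restriction on the depth or on the parity of the dimensions of the strata. Theorem \ref{t:C} follows from a formula for a single, not necessarily unitary, flat bundle, in which $\log(T/\tau)$ is an alternating sum of contributions from the stars of the simplices (Theorem \ref{t:CM}).

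Let us compare these results with earlier work. For compact smooth $X$, Theorem \ref{t:A} is due to Br\"uning and Ma \cite{BrMa13}, and we use their theorem to evaluate the local term. Pfaff \cite{Pfa13} treated hyperbolic manifolds with cusps, including the anomaly at a cross section of the cusp. Vertman \cite{Ver14} and Lye and Vertman \cite{LyVe24} extended \eqref{eq:Lesch} to classes of complete manifolds with renormalized heat expansions; they retain (a) and (c). Cheeger--M\"uller theorems are known for isolated cones by Ludwig \cite{Lud20} and Hartmann and Spreafico \cite{HaSp20}, and for certain wedges by Albin, Rochon and Sher \cite{ARS22} and Hartmann and Vertman \cite{HaVe23}. These singularities have depth one.

Two limitations should be stated. First, we do not evaluate the contributions of the stars in closed form. Already for isolated cones in odd dimensions the correction involves the spectrum of the link \cite{Lud20,HaSp20}, and in their settings the papers just cited give more explicit formulas than ours. Second, we do not treat the case where $0$ lies in the essential spectrum. Some such cases, with $H^\bullet(Y;F)=0$, are covered in \cite{Ver14,LyVe24}.

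Our method does not move boundary conditions. We form the total complex of an exact sequence and multiply the maps of the sequence by a parameter $\lambda$. This is a bounded perturbation, so neither the domain nor the propagation speed depends on $\lambda$. As $\lambda\to0$ the terms of the gluing formula appear, and as $\lambda\to\infty$ the spectrum moves to infinity. The deformation is modelled on the treatment of exact sequences of holomorphic bundles by Bismut, Gillet and Soul\'e \cite{BGS88}. Mapping cones were used to compare torsions in \cite{Vis95,BFK01}. The relation between small eigenvalues and spectral sequences is familiar from \cite{Far95}; a finite-dimensional model like ours is used in \cite{Mic26}. Localization by the wave equation is the method of \cite{CGT82}.

Section \ref{s:T} introduces a truncated torsion which exists without heat expansions. Section \ref{s:E} contains the trace estimates and Section \ref{s:D} the main technical result, Theorem \ref{t:main}. The gluing formulas are derived in Section \ref{s:G}, and pseudomanifolds are treated in Section \ref{s:CM}.

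\section{Hilbert complexes and the truncated torsion}\label{s:T}

\subsection{The truncated torsion}
We use Hilbert complexes $(\sD,D)$ in the sense of \cite{BrLe92}. Put $\DD=D+D^*$ and $\Delta=\DD^2$. Let $P$ be the projection onto $\ker\Delta$, let $N$ be the degree operator, and put $\Str=\Tr((-1)^N\,\cdot\,)$. Cohomology always carries the scalar product of $\ker\Delta$.

The complex is \emph{Fredholm} if its unreduced cohomology is finite-dimensional. Equivalently, $0$ is not in the essential spectrum of $\Delta$ \cite[Thm.~2.4]{BrLe92}. We call it \emph{summable} if $(\DD-i)^{-1}$ lies in a Schatten class $\cL^q$, $q<\infty$. Summability passes to tensor products. It is also invariant under bounded chain isomorphisms, by the min--max principle for the quotient $\|D\omega\|^2/\operatorname{dist}(\omega,\ker D)^2$.

With Euler's constant $\gamma$ put, for $t>0$,
\[
\ell_t(\mu)=\int_t^\infty e^{-u\mu}\,\frac{du}u\quad(\mu>0),\qquad \ell_t(0)=-\gamma-\log t .
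\]
Then
\begin{equation}\label{eq:ell}
\ell_t(\mu)=\ell_t(0)-\log\mu+o(1),\qquad\mu\to0+.
\end{equation}
The \emph{truncated torsion} of a summable complex is
\[
\log T_t=\tfrac12\Str\bigl(N\ell_t(\Delta)\bigr).
\]
With $\theta(t)=\Str(N(e^{-t\Delta}-P))$ we have $\zeta_T(s)=\frac1{2\Gamma(s)}\int_0^\infty t^{s-1}\theta(t)\,dt$ for large $\operatorname{Re}s$.

The same definitions apply to a pair of Fredholm complexes $\sD,\sD'$ in one Hilbert space, if the operators are subtracted before the trace is taken. We then write $\log T_t(\sD,\sD')$. For the pairs considered below, Proposition \ref{p:schwartz} shows that these traces exist, that $\theta(t)=O(t^{-M})$ as $t\to0$ for some $M$, and that $\theta$ decays exponentially as $t\to\infty$. For the last assertion one cuts off the Gaussian inside the spectral gap.

Throughout, $O(t^\infty)$ refers to $t\to0+$.

\begin{lemma}\label{l:zeta}
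If a linear combination of absolute or relative truncated torsions equals $c+O(t^\infty)$, then the same combination of the functions $\zeta_T$ is entire and has derivative $c$ at $s=0$.
\end{lemma}

\begin{proof}
We have $u(t):=\frac12\int_t^\infty\theta(v)\frac{dv}v=\log T_t+\frac12\Str(NP)(\gamma+\log t)$. Integration by parts gives $\zeta_T(s)=\frac s{\Gamma(s)}\int_0^\infty t^{s-1}u(t)\,dt$. For the given combination the integral is $c/s+c'(\gamma/s-1/s^2)$ plus an entire function, with a constant $c'$. The claim follows since $s/\Gamma(s)=s^2+\gamma s^3+\cdots$ is entire.
\end{proof}

\subsection{Torsion of a spectral sequence}
For an isomorphism $A$ of finite-dimensional Hilbert spaces put $\Det A=\det(A^*A)^{1/2}$. A finite-dimensional Hilbert complex has the torsion
\[
\log\tau(C,d)=\sum_j(-1)^j\log\Det\bigl(d_j:(\ker d_j)^\perp\to\operatorname{im}d_j\bigr).
\]
For a graded isomorphism write $\log\Det_s\alpha=\sum_j(-1)^j\log\Det\alpha_j$. If $\alpha:C\to C'$ is a chain isomorphism, then \cite[Sec.~2.2]{Les13}
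\begin{equation}\label{eq:iso}
\log\tau(C)=\log\tau(C')+\log\Det_s\alpha-\log\Det_sH(\alpha).
\end{equation}

Let $\cE=(E_r,d_r)_{r\ge1}$ be a spectral sequence converging to zero, with $E_1$ a finite-dimensional bigraded Hilbert space. Each page inherits a scalar product as the cohomology of the previous one. Using the total degree we put
\[
\log\tau(\cE)=\sum_{r\ge1}\log\tau(E_r,d_r).
\]
The following facts are standard, cf.\ \cite{Fre92}.

\begin{lemma}\label{l:ss}
\textup{(1)} For an isomorphism $\phi:\cE\to\cE'$ we have $\log\tau(\cE)=\log\tau(\cE')+\log\Det_s(\phi|E_1)$.

\textup{(2)} For a finite-dimensional acyclic filtered Hilbert complex $C$ with spectral sequence $\cE$ we have $\log\tau(C)=\log\tau(E_0,d_0)+\log\tau(\cE)$.

\textup{(3)} Let $0\to C_0\to C_1\to C_2\to0$ be an exact sequence of Fredholm complexes with long exact sequence $\sH$, and let $\cE$ be the spectral sequence with $E_1^{p,j}=H^j(C_p)$. Then $\tau(\cE)=\tau(\sH)$.
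\end{lemma}

\begin{proof}
For (1), apply \eqref{eq:iso} on each page and add.

For (2), Gaussian elimination gives a homogeneous basis, adapted to the filtration, which consists of pairs $v,dv$. If this basis is declared orthonormal, all three terms vanish. A change of scalar product alters both sides by the same amount, by \eqref{eq:iso} and (1), because a filtered isomorphism has the same determinant as its associated graded map.

In (3), $d_1$ consists of the two induced maps $\alpha_*,\beta_*$, and $d_2:\ker\alpha_*\to\operatorname{coker}\beta_*$ is, up to sign, the inverse of the connecting homomorphism $\partial$. Hence both logarithms equal $\sum_j(-1)^j(\log\Det\alpha_j-\log\Det\beta_j+\log\Det\partial_j)$, each map being taken from the orthogonal complement of its kernel onto its image.
\end{proof}

\section{Trace estimates and finite propagation speed}\label{s:E}

\subsection{Standing assumptions}\label{ss:SA}
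Let $Z\subset\R^n$ be compact. A Hilbert complex \emph{over $Z$} carries a projection valued measure on $Z$ which commutes with $N$. Thus bounded Borel functions on $Z$ act on it, and vectors have supports in $Z$. A bounded operator is \emph{local} if it commutes with this action. We require that every $\varphi\in C^\infty(\R^n)$ preserves $\sD$ and that
\[
[D,\varphi]=\sum_k(\partial_k\varphi)\,c_k
\]
with fixed local operators $c_k$. By taking adjoints, $\varphi$ preserves $\dom\DD$, and $[\DD,\varphi]=\sum_k(\partial_k\varphi)(c_k-c_k^*)$. For de Rham complexes the structure will come from a Lipschitz map $\pi:X\to Z$, with $c_k=d\pi_k\wedge$.

A \emph{split sequence} is a sequence
\[
\bC:\quad0\to C_0\xrightarrow{\ \delta\ }C_1\xrightarrow{\ \delta\ }\cdots\xrightarrow{\ \delta\ }C_l\to0
\]
of Hilbert complexes over $Z$ and local chain maps with $\delta^2=0$ which has the following property. There are bounded maps $h:C_p\to C_{p-1}$, preserving degrees and domains, such that $\delta h+h\delta=1$ and $Dh-hD$ is bounded. The maps $h$ need not be local.

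On $H=\bigoplus_pC_p$ let $N_h$ be multiplication by $p$ on $C_p$. From now on $N$ and $\Str$ on $H$ refer to the total degree. For $\lambda\ge0$ the operator
\[
D_\lambda=(-1)^{N_h}D+\lambda\delta
\]
defines a Hilbert complex, with
\[
\DD_\lambda=\DD_0+\lambda S,\qquad S=\delta+\delta^*,\qquad\Delta_\lambda=\DD_\lambda^2 .
\]
Neither $\dom\DD_\lambda$ nor $[\DD_\lambda,\varphi]$ depends on $\lambda$.

Two sequences \emph{agree over} a relatively open set $O\subset Z$ if their spaces $1_OH$ are identified by a unitary map which respects the bigrading, the action of functions and $\delta$, and which identifies the elements of $\dom D_0$ with compact support in $O$ and the action of $D_0$ on them. The same then holds for $D_0^*$, and hence for $\DD_\lambda$. Indeed, if $\varphi\in C_c^\infty(O)$ equals $1$ near $\supp v$, then $\langle v,D_0u\rangle=\langle v,D_0\varphi u\rangle$.

We treat two situations simultaneously.
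\begin{enumerate}
\item[(S)] $\bC$ is a split sequence of summable complexes.
\item[(R)] $\bC,\bC'$ are split sequences of Fredholm complexes over $Z=[-b,b]$. They have the same Hilbert spaces, the same action of functions and the same $\delta$, and they agree over $Z\setminus\{0\}$ via the identity. Moreover, there is a $q$ such that $\varphi(\DD_0-i)^{-1}$ and $\varphi(\DD_0'-i)^{-1}$ lie in $\cL^q$ for all $\varphi\in C_c^\infty(-b,b)$.
\end{enumerate}
We take $q$ to be an integer. If $A$ is an operator constructed from $\bC$, then $\rel A$ means $A$ in case (S). In case (R) it means $A-A'$, where $A'$ is constructed in the same way from $\bC'$.

\subsection{Trace estimates}
In case (R) the following estimates are of the kind used for relative determinants, cf.\ \cite{Car02}. A \emph{word of length $k$} is a product $a_0R_1a_1\cdots R_ka_k$ with local operators $a_j$ and resolvents $R_j=(\DD_{\lambda_j}-z_j)^{-1}$, $z_j\notin\R$.

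\begin{lemma}\label{l:words}
If $w$ is a word of length $k>2q$, then $\rel w$ is of trace class. Its trace norm is bounded by a polynomial in the quantities $\|a_j\|$, $\lambda_j$, $|z_j|$, $|\operatorname{Im}z_j|^{-1}$. Furthermore, $\Tr\rel w$ is invariant under cyclic permutations of the factors of $w$.
\end{lemma}

\begin{proof}
For $R=(\DD_\lambda-z)^{-1}$ we have $R=(\DD_0-i)^{-1}\bigl(1+(z-i-\lambda S)R\bigr)$. Together with H\"older's inequality this settles case (S).

In case (R) it shows that $\varphi R,\varphi R'\in\cL^q$ for $\varphi\in C_c^\infty(-b,b)$. Consider mixed words, in which resolvents of both $\bC$ and $\bC'$ may occur. If $\psi\in C_c^\infty(-b,b)$ equals $1$ on $\supp\varphi$, then
\[
\varphi R=\varphi R\,\bigl(\psi+[\DD_0,\psi]R\bigr),
\]
and likewise for $R'$. The operator $[\DD_0,\psi]$ is local and has compact support in $(-b,b)$. By induction on $l\le q$ it follows that $\varphi v\in\cL^{q/l}$ for every such $\varphi$ and every mixed word $v$ of length at least $l$. By taking adjoints the same holds for $v\varphi$. Consequently a mixed word of length at least $2q$ is of trace class as soon as a factor $\varphi$ is inserted anywhere.

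Now let $\varphi=1$ near $0$. Since the sequences agree away from $0$, we have $(\DD_\lambda-z)(1-\varphi)R'=1-\varphi-[\DD_0',\varphi]R'$. Therefore
\begin{equation}\label{eq:RR}
R-R'=R\varphi-\varphi R'+R[\DD_0',\varphi]R' .
\end{equation}
So a mixed word of length at least $2q$ becomes trace class when one resolvent is replaced by $R-R'$. The operator $\rel w$ is a telescoping sum of such terms, and all bounds obtained are polynomial.

Moving a local factor from one end of $w$ to the other does not change $\Tr\rel w$. For a resolvent we write
\[
\rel{Rv}=(R-R')v+R'\rel v,\qquad\rel{vR}=v(R-R')+\rel vR' .
\]
All four summands are of trace class, and $\Tr AB=\Tr BA$ for bounded $A,B$ whenever both products are of trace class.
\end{proof}

\begin{prop}\label{p:schwartz}
For a Schwartz function $f$ the map $\lambda\mapsto\rel{f(\DD_\lambda)}$ is $C^1$ on $[0,\infty)$ with values in $\cL^1$. There are a number $M$ and a continuous seminorm $|\cdot|_*$ on the Schwartz space such that
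\[
\bigl\|\rel{f(\DD_\lambda)}\bigr\|_1+\bigl\|\partial_\lambda\rel{f(\DD_\lambda)}\bigr\|_1\le(1+\lambda)^M|f|_* .
\]
\end{prop}

\begin{proof}
Put $R_\lambda(z)=(\DD_\lambda-z)^{-1}$. By the identity $R_\mu-R_\lambda=(\lambda-\mu)R_\mu SR_\lambda$ and Lemma \ref{l:words}, the operators $\rel w$ are smooth functions of the $\lambda_j$ in trace norm, and their derivatives are given by longer words. Write $f(x)=(x-i)^{-2q}g(x)$. The Helffer--Sj\"ostrand formula reads
\[
f(\DD_\lambda)=\frac1\pi\int_\C\bar\partial\tilde g(z)\,R_\lambda(z)R_\lambda(i)^{2q}\,d^2z .
\]
For any given $M'$ the almost analytic extension $\tilde g$ can be chosen with support in $|\operatorname{Im}z|\le1$ and with $|\bar\partial\tilde g(z)|$ bounded by $|\operatorname{Im}z|^{M'}(1+|z|)^{-M'}$ times a Schwartz seminorm of $g$. Now apply Lemma \ref{l:words}.
\end{proof}

\begin{prop}\label{p:var}
For $\lambda\ge0$ and $t>0$,
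\[
\lambda\partial_\lambda\Str\rel{Ne^{-t\Delta_\lambda}}=2t\,\partial_t\Str\rel{N_he^{-t\Delta_\lambda}} .
\]
\end{prop}

\begin{proof}
We drop the index $\lambda$ from $\DD_\lambda$ and $\Delta_\lambda$. The odd operator $\EE=D_\lambda-D_\lambda^*$ commutes with $\Delta$ and satisfies
\[
[N,\DD]=\EE,\qquad[N_h,\EE]=\lambda S,\qquad\EE^2=-\Delta .
\]
Let $Q=(\Delta-z^2)^{-1}=R(z)R(-z)$. Then $\DD Q=\frac12(R(z)+R(-z))$ and $\EE Q=[N,\DD Q]$ are linear combinations of words. Fix $k$ large and write $\langle A\rangle=\Str\rel{Q^2AQ^{k-1}}$. In the following expressions each unbounded factor is absorbed by a neighbouring $Q$, so Lemma \ref{l:words} justifies the cyclic permutations:
\begin{align*}
\partial_\lambda\Str\rel{NQ^k}&=-k\langle N\DD S+NS\DD\rangle=-k\langle N\DD S-\DD NS\rangle=-k\langle\EE S\rangle,\\
\lambda\langle\EE S\rangle&=\langle\EE N_h\EE-\EE^2N_h\rangle=-2\langle\EE^2N_h\rangle=2\langle\Delta N_h\rangle .
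\end{align*}
Thus $\lambda\partial_\lambda\Str\rel{Nf(\Delta)}=2\Str\rel{N_h\Delta f'(\Delta)}$ for $f(\mu)=(\mu-\xi)^{-k}$, $\xi\notin[0,\infty)$. Up to a factor depending only on $t$ and $k$, the function $e^{-t\mu}$ is the integral of $e^{-t\xi}(\mu-\xi)^{-k}$ over the curve at distance $1$ from $[0,\infty)$. The polynomial bounds of Lemma \ref{l:words} allow us to integrate the identity over this curve.
\end{proof}

\subsection{Finite propagation speed}

\begin{lemma}\label{l:wave}
Let $\bC,\tilde\bC$ agree over $O$, and let $\Omega$ be a Borel set with closure in $O$. There is an $\varepsilon>0$ such that $1_\Omega f(\DD_\lambda)1_\Omega=1_\Omega f(\tilde\DD_\lambda)1_\Omega$ for all $\lambda\ge0$ and all Schwartz functions $f$ with $\supp\hat f\subset[-\varepsilon,\varepsilon]$.
\end{lemma}

\begin{proof}
Choose a smooth $\psi\ge0$ which vanishes on a neighbourhood $\Omega_1$ of $\overline\Omega$ and equals $1$ on $Z\setminus\Omega_2$, where $\Omega_2\subset O$ is compact. Let $u\in\dom\DD_0$ be supported in $\Omega_1$ and put $u_s=e^{is\DD_\lambda}u$. The commutator formula gives, for $k>0$,
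\[
\Bigl|\frac d{ds}\|e^{k\psi}u_s\|^2\Bigr|=\bigl|\langle[\DD_0,e^{2k\psi}]u_s,u_s\rangle\bigr|\le2kv\,\|e^{k\psi}u_s\|^2,
\]
with $v>0$ independent of $k$ and $\lambda$. Hence $\|1_{Z\setminus\Omega_2}u_s\|\le e^{k(v|s|-1)}\|u\|$. Letting $k\to\infty$ we see that $u_s$ is supported in $\Omega_2$ for $|s|<1/v$. For these $s$ it therefore solves $\partial_su_s=i\tilde\DD_\lambda u_s$, so that $u_s=e^{is\tilde\DD_\lambda}u$. Every vector in $1_\Omega H$ is a limit of such vectors $u$. The claim follows by Fourier inversion.
\end{proof}

\section{The main deformation result}\label{s:D}

The Standing Assumptions \ref{ss:SA} remain in force. Let $\cE$ be the spectral sequence of $\bC$ with $E_1^{p,j}=H^j(C_p)$. It converges to zero because $\bC$ is exact. In case (S) the \emph{defect} of $\bC$ is
\begin{equation}\label{eq:defect}
\df_t=\sum_p(-1)^p\log T_t(C_p)+\log\tau(\cE).
\end{equation}
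In case (R) we put $\df_t=\sum_p(-1)^p\log T_t(C_p,C_p')+\log\tau(\cE)-\log\tau(\cE')$.

\begin{theorem}\label{t:main}
For every Borel set $\Omega\subset Z$ and every $t>0$ the integral
\[
\mu_t(\Omega)=\int_0^\infty\Str\rel{1_\Omega N_h\bigl(e^{-t\Delta_\lambda}-e^{-t\lambda^2}e^{-t\Delta_0}\bigr)}\,\frac{d\lambda}\lambda
\]
converges absolutely. Moreover:
\begin{enumerate}
\item $\df_t=\mu_t(Z)$.
\item If two sequences of type \textup{(S)} agree over a neighbourhood of $\overline\Omega$, then their values $\mu_t(\Omega)$ differ by $O(t^\infty)$.
\item If two pairs of type \textup{(R)} agree over a neighbourhood of $0$, by the same unitary map for both members, then their defects differ by $O(t^\infty)$.
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section. In case (R), statements about $\bC$ apply to $\bC'$ as well.

\subsection{Large $\lambda$}
We have $D_\lambda h+hD_\lambda=\lambda+a$, where $a=D_0h+hD_0$ is bounded, preserves the domain and lowers $p$ by one. So $a$ is nilpotent. For $\lambda>0$ the chain map $\lambda+a$ is therefore both invertible and null-homotopic. Hence $D_\lambda$ is acyclic and $\DD_\lambda$ is invertible. For $u\in\dom\DD_0$ we also obtain
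\[
(\lambda-\|a\|)\|u\|^2\le|\langle hu,D_\lambda^*u\rangle|+|\langle hD_\lambda u,u\rangle|\le2\|h\|\,\|u\|\,\|\DD_\lambda u\| .
\]
Thus for each $\lambda_0>0$ there is a $c>0$ with $|\DD_\lambda|\ge c\lambda$ for all $\lambda\ge\lambda_0$. Apply Proposition \ref{p:schwartz} to $e^{-tx^2}\eta(x/c\lambda)$, where $\eta$ is smooth, vanishes on $[-\frac12,\frac12]$ and equals $1$ outside $(-1,1)$. With new constants this gives
\begin{equation}\label{eq:tail}
\bigl\|\rel{e^{-t\Delta_\lambda}}\bigr\|_1\le C\lambda^M(t+t^{-1})^Me^{-ct\lambda^2},\qquad\lambda\ge\lambda_0,\quad t>0 .
\end{equation}
So $\mu_t(\Omega)$ converges at $\infty$. It converges at $0$ because the operator in the integrand is $O(\lambda)$ in trace norm, again by Proposition \ref{p:schwartz}.

Fix $t$ and put $L(\lambda)=\frac12\Str\rel{N\ell_t(\Delta_\lambda)}$ for $\lambda\ge0$. For $\lambda>0$ this equals $\frac12\int_t^\infty\Str\rel{Ne^{-u\Delta_\lambda}}\frac{du}u$. Proposition \ref{p:var} and \eqref{eq:tail} yield
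\begin{equation}\label{eq:L}
\lambda L'(\lambda)=-\Str\rel{N_he^{-t\Delta_\lambda}}\quad(\lambda>0),\qquad\lim_{\lambda\to\infty}L(\lambda)=0 .
\end{equation}

\subsection{Small $\lambda$}
Let $P$ be the projection onto $\mathcal K=\ker\Delta_0=E_1$ and let $G=D_0^*\Delta_0^{-1}(1-P)$. Then $D_0G+GD_0=1-P$ and $G^2=GP=PG=0$. Since $G\delta$ raises $p$, it is nilpotent, and we can define
\[
\iota_\lambda=(1+\lambda G\delta)^{-1}|_{\mathcal K},\qquad d_\lambda=\lambda P\delta\iota_\lambda:\mathcal K\to\mathcal K .
\]
We have $P\iota_\lambda=1$ and $G\iota_\lambda=0$. If $u\in\dom D_0$ and $Gu=0$, then $GD_\lambda u=(1+\lambda G\delta)u-Pu$. Hence the range of $\iota_\lambda$ is $\{u\in\dom D_0:Gu=GD_\lambda u=0\}$, which is a subcomplex. It follows that $D_\lambda\iota_\lambda=\iota_\lambda PD_\lambda\iota_\lambda=\iota_\lambda d_\lambda$.

Write $d$ for $d_\lambda$ at $\lambda=1$. The chain map $\iota_1$ preserves the filtration by $p$ and induces the identity on $E_1$. So $(\mathcal K,d)$ is acyclic and has spectral sequence $\cE$, and its differential on $E_0$ vanishes. Furthermore $d_\lambda=\lambda^{N_h}d\,\lambda^{-N_h}$. Lemma \ref{l:ss}(2) and \eqref{eq:iso} now give
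\begin{equation}\label{eq:model}
\log\tau(\mathcal K,d_\lambda)=\log\tau(\cE)-\Str(N_hP)\log\lambda .
\end{equation}

Choose $\varepsilon>0$ such that $\DD_0$ has no nonzero spectrum in $[-3\varepsilon,3\varepsilon]$. For $\lambda\|S\|<\varepsilon$ the operator $|\DD_\lambda|$ has no spectrum in $[\varepsilon,2\varepsilon]$. Its spectral projection $\Pi_\lambda$ for $[0,\varepsilon)$ is a chain map and tends to $P$ in norm as $\lambda\to0$. Thus $\Pi_\lambda\iota_\lambda:(\mathcal K,d_\lambda)\to(\Pi_\lambda H,D_\lambda)$ is a chain isomorphism for small $\lambda$, and its determinants tend to $1$. By \eqref{eq:ell} and \eqref{eq:iso},
\[
\tfrac12\Str\bigl(N\Pi_\lambda\ell_t(\Delta_\lambda)\bigr)=\tfrac12\ell_t(0)\Str(NP)+\log\tau(\mathcal K,d_\lambda)+o(1).
\]
The remaining part $(1-\Pi_\lambda)\ell_t(\Delta_\lambda)$ equals $f(\DD_\lambda)$ for a Schwartz function $f$ independent of $\lambda$. Its contribution to $L$ is continuous at $\lambda=0$ by Proposition \ref{p:schwartz}.

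Put $\kappa=\Str\rel{N_hP}$. By Proposition \ref{p:var} at $\lambda=0$, the function $\Str\rel{N_he^{-u\Delta_0}}$ is constant in $u$, and letting $u\to\infty$ shows that it equals $\kappa$. Hence $\Str\rel{N_h\ell_t(\Delta_0)}=\kappa\ell_t(0)$. Since $N-N_h$ is the degree within $C_p$, the number $L(0)-\frac\kappa2\ell_t(0)$ is the alternating sum of truncated torsions occurring in $\df_t$. Together with \eqref{eq:model} and \eqref{eq:ell} we obtain
\begin{equation}\label{eq:small}
L(\lambda)=\df_t+\frac\kappa2\ell_t(0)-\kappa\log\lambda+o(1)=\df_t+\frac\kappa2\ell_t(\lambda^2)+o(1),\qquad\lambda\to0+ .
\end{equation}

\subsection{Proof of Theorem \ref{t:main}}
By \eqref{eq:small} and \eqref{eq:L}, the function $L(\lambda)-\frac\kappa2\ell_t(\lambda^2)$ tends to $\df_t$ at $0$ and to $0$ at $\infty$. Applying $\lambda\partial_\lambda$ to it gives
\[
-\Str\rel{N_he^{-t\Delta_\lambda}}+\kappa e^{-t\lambda^2}=-\Str\rel{N_h\bigl(e^{-t\Delta_\lambda}-e^{-t\lambda^2}e^{-t\Delta_0}\bigr)} .
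\]
This proves (1).

For (2) and (3) let $t\le1$. By \eqref{eq:tail} the range $\lambda\ge1/t$ contributes $O(t^\infty)$ to $\mu_t(\Omega)$. Given $\varepsilon>0$, multiply the Fourier transform of $e^{-tx^2}$ by a fixed cut-off function which is supported in $[-\varepsilon,\varepsilon]$ and equals $1$ near $0$. This gives a decomposition $e^{-tx^2}=f_t(x)+r_t(x)$ with $\supp\hat f_t\subset[-\varepsilon,\varepsilon]$ and $|r_t|_*=O(t^\infty)$. Proposition \ref{p:schwartz} shows that
\[
\bigl\|\rel{r_t(\DD_\lambda)-e^{-t\lambda^2}r_t(\DD_0)}\bigr\|_1\le C\lambda(1+\lambda)^{M+1}|r_t|_* .
\]
Therefore
\begin{equation}\label{eq:band}
\mu_t(\Omega)=\int_0^{1/t}\Str\rel{1_\Omega N_h\bigl(f_t(\DD_\lambda)-e^{-t\lambda^2}f_t(\DD_0)\bigr)1_\Omega}\,\frac{d\lambda}\lambda+O(t^\infty).
\end{equation}
Assertion (2) now follows from Lemma \ref{l:wave}.

For (3) split $Z$ into a small interval around $0$ and its complement. Over the complement the integrand in \eqref{eq:band} vanishes, by Lemma \ref{l:wave} applied to $\bC$ and $\bC'$. Over the interval it is the same for both pairs, by the same lemma.\qed

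\section{The gluing formulas}\label{s:G}

In this section $X$ is a smooth manifold and $F$ is a flat bundle over $X$. The Riemannian metric $g$ and the Hermitian metric $h^F$ are measurable and locally uniformly equivalent to smooth ones. An ideal boundary condition is a Hilbert complex of closed extensions of the twisted exterior derivative, lying between the minimal and the maximal one. We often omit $F$ from the notation.

\subsection{Standing assumptions for a cut along a hypersurface}\label{ss:cut}
Let $Y\subset X$ be a hypersurface, not necessarily compact, with an open collar $W=(-c,c)\times Y$. We assume that the collar coordinate extends to a continuous function $x:X\to[-c,c]$ with $|x|=c$ outside $W$, and we put $X^\pm=\{\pm x>0\}$. Over $W$ we identify $F$ with the pull-back of $F|_Y$ by parallel transport. Let $\sD(X)$ be an ideal boundary condition, and assume:
\begin{enumerate}
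\item[(A1)] On $W$, the metrics $g$ and $h^F$ are uniformly equivalent to product metrics.
\item[(A2)] $\sD(X)$ is preserved by all Lipschitz functions of $x$ which are constant near $c$ and near $-c$.
\item[(A3)] There is a summable ideal boundary condition $\sD(Y)$ such that, for each $b<c$, the complexes $\sD(X)$ and $\sD(W):=\sD_{\max}(-c,c)\,\hat\otimes\,\sD(Y)$ contain the same forms supported in $[-b,b]\times Y$.
\item[(A4)] $\sD(X)$ is Fredholm.
\end{enumerate}
For compact $Y$, conditions (A1) and (A3) hold automatically, and (A2) says that the ideal boundary conditions on the two sides do not interact. Examples of non-compact $Y$ with a summable ideal boundary condition are given by Lemma \ref{l:cone}. We write $\chi(Y;F)$ for the Euler characteristic of $\sD(Y)$.

Let $\sD(X^-,Y)$ consist of the elements of $\sD(X)$ which vanish on $X^+$, and let $\sD(X^+)$ consist of the restrictions to $X^+$ of elements of $\sD(X)$. For compact $Y$ these are the usual relative and absolute boundary conditions. Put $\sD(X^{\rm cut})=\sD(X^-,Y)\oplus\sD(X^+)$ and consider
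\begin{align*}
\bC&:\quad0\to\sD(X^-,Y)\to\sD(X)\to\sD(X^+)\to0,\\
\bC'&:\quad0\to\sD(X^-,Y)\to\sD(X^{\rm cut})\to\sD(X^+)\to0 .
\end{align*}
We fix $b<c$ and regard these as sequences over $[-b,b]$, by truncating $x$ at $\pm b$.

\begin{lemma}\label{l:pair}
$(\bC,\bC')$ is a pair of type \textup{(R)}.
\end{lemma}

\begin{proof}
Let $\Phi(x,y)=(|x|,y)$. The pull-back $\Phi^*$ is a bounded chain map of $\sD(W)$, since it is one on the interval factor. Choose $\varphi\in C_c^\infty(-b,b)$ equal to $1$ near $0$ and put
\[
e(\omega|_{X^+})=\Phi^*(\varphi\omega)+1_{X^+}(1-\varphi)\omega .
\]
By (A1)--(A3) this is an $L^2$-bounded extension operator $\sD(X^+)\to\sD(X)$, and $de-ed$ is bounded. In particular $d$ is closed on $\sD(X^+)$. It is clearly closed on $\sD(X^-,Y)$. The maps $e$ and $\omega\mapsto\omega-e(\omega|_{X^+})$ split $\bC$, and $\bC'$ splits trivially. The two sequences agree away from $0$ by (A2).

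The complex $\sD(W)$ is summable for the product metrics, hence for $g,h^F$ by (A1). The chain map $\Phi^*$ makes it isomorphic to $\sD(W^{\rm cut})$, which is therefore summable too. By (A3) the sequences for $X$ and for $W$ agree over $(-b,b)$. So any $\varphi\in C_c^\infty(-b,b)$ maps $\dom\DD_0$ and $\dom\DD_0'$ continuously into the corresponding domains for $W$. This gives the Schatten condition in (R).

Finally, the identity \eqref{eq:RR}, whose proof does not use the Fredholm property, shows that $R-R'$ is compact. Hence $\DD_0$ and $\DD_0'$ have the same essential spectrum in each column. By (A4), $\sD(X^{\rm cut})$ and its two summands are Fredholm.
\end{proof}

\subsection{Gluing along a hypersurface}
Let $\sH$ be the long exact sequence of $\bC$. The long exact sequence of $\bC'$ has torsion $1$. By Lemma \ref{l:ss}(3) the defect of the pair is therefore
\[
\df_t(X,Y)=\log\tau(\sH)-\log T_t\bigl(\sD(X),\sD(X^{\rm cut})\bigr).
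\]

\begin{theorem}\label{t:glue}
Assume \textup{(A1)--(A4)}.
\begin{enumerate}
\item Modulo $O(t^\infty)$, the defect $\df_t(X,Y)$ depends only on $\sD(Y)$ and on the restriction of $g,F,h^F$ to $(-\varepsilon,\varepsilon)\times Y$, for arbitrarily small $\varepsilon>0$.
\item If $g$ and $h^F$ are product on such a collar, then $\df_t(X,Y)=\frac12\log2\cdot\chi(Y;F)+O(t^\infty)$. Consequently the relative function $\zeta_T$ is entire and \eqref{eq:Lesch} holds.
\item If $Y$ is compact and $g,h^F$ are smooth near $Y$, then the relative function $\zeta_T$ is meromorphic in $\C$ and regular at $0$, and
\begin{equation}\label{eq:BM}
\zeta_T'(0)=\log\tau(\sH)-\frac12\log2\cdot\chi(Y;F)+\rk F\int_YB(\nabla^{TX^+}).
\end{equation}
\end{enumerate}
\end{theorem}

Theorem \ref{t:A} is contained in part (3).

\begin{proof}
Part (1) follows from Lemma \ref{l:pair} and Theorem \ref{t:main}(3).

For (2) we may assume, by (1), that $X=W$ with product structures. The reflection $x\mapsto-x$ splits $\sD(W)$ orthogonally into an even and an odd subcomplex. Restriction, multiplied by $\sqrt2$, maps the even one unitarily onto $\sD(W^+)$ and the odd one unitarily onto $\sD(W^-,Y)$. So the relative truncated torsion vanishes. The complex $\sD(W^-,Y)$ is acyclic, and $H^j(W)\to H^j(W^+)$ is $2^{-1/2}$ times a unitary map between spaces of dimension $\dim H^j(Y)$. Hence $\log\tau(\sH)=\frac12\log2\cdot\chi(Y;F)$. The last assertion follows from Lemma \ref{l:zeta}.

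For (3) we use the gluing theorem of Br\"uning and Ma \cite{BrMa13}. In the present notation it states that \eqref{eq:BM} holds when $X$ is closed and $g,h^F$ are arbitrary smooth metrics. Let $X_0=(\R/4c\mathbb Z)\times Y$, with the flat bundle pulled back from $Y$, and cut it along $Y_0=\{0,2c\}\times Y$. Choose smooth metrics which coincide with those of $X$ near $\{0\}\times Y$ and are product near $\{2c\}\times Y$. Near $Y_0$ these data coincide with those of the disjoint union of $X$ and a product cylinder. By (1) and (2),
\[
\df_t(X,Y)=\df_t(X_0,Y_0)-\frac12\log2\cdot\chi(Y;F)+O(t^\infty).
\]
By Lemma \ref{l:zeta} the relative functions $\zeta_T$ of $X$ and $X_0$ differ by an entire function, and the value of $\zeta_T'(0)-\log\tau(\sH)$ for $X$ exceeds that for $X_0$ by $\frac12\log2\cdot\chi(Y;F)$. Now apply \eqref{eq:BM} to $X_0$, noting that $\chi(Y_0;F)=2\chi(Y;F)$ and that $B$ vanishes on the product component.
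\end{proof}

The comparison of absolute and relative boundary conditions in \cite{Les13} extends to singular $Y$ as well.

\begin{cor}
In the situation of Theorem \ref{t:glue}\textup{(2)} let $\sH_Y$ be the long exact sequence of the pair $(X^-,Y)$. Then
\[
\log\frac{T(X^-;F)}{T(X^-,Y;F)\,T(Y;F)}=\log\tau(\sH_Y),
\]
where the combination of functions $\zeta_T$ defining the left hand side is entire.
\end{cor}

\begin{proof}
For small $l>0$ cut $X^-$ along $Y_1=\{-l\}\times Y$ into $X_1$ and $V=(-l,0)\times Y$. Apply Theorem \ref{t:glue}(2) to $\sD(X^-)$ and to $\sD(X^-,Y)$, with long exact sequences $\sH_1$ and $\sH_2$, and subtract:
\[
\log T_t\bigl(\sD(X^-),\sD(X^-,Y)\bigr)=\log T_t(V)-\log T_t(V,Y)+\log\frac{\tau(\sH_1)}{\tau(\sH_2)}+O(t^\infty).
\]
The product formula $\zeta_T(C\hat\otimes C')=\chi(C)\zeta_T(C')+\chi(C')\zeta_T(C)$ \cite[Sec.~2.1]{Les13} holds for summable complexes and large $\operatorname{Re}s$. With the Riemann zeta function $\zeta_R$ it gives
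\[
\zeta_T(V)-\zeta_T(V,Y)-\zeta_T(Y)=\tfrac12\chi(Y;F)\,(l/\pi)^{2s}(4^s-2)\,\zeta_R(2s).
\]
This function is entire, with derivative $\frac12\chi(Y;F)\log l$ at $0$.

Since $\sD(V,Y)$ is acyclic, $\sH_2$ consists of the isomorphisms $H^j(X_1,Y_1)\to H^j(X^-,Y)$. Together with the isomorphisms $H^j(V)\to H^j(Y)$, which are $l^{-1/2}$ times unitary maps, they carry $\sH_1$ to $\sH_Y$. By \eqref{eq:iso}, $\log(\tau(\sH_1)/\tau(\sH_2))=\log\tau(\sH_Y)-\frac12\chi(Y;F)\log l$. Lemma \ref{l:zeta} completes the proof.
\end{proof}

\subsection{Open covers}
Let $U_1,\dots,U_n$ be an open cover of $X$. Let $\rho=(\rho_1,\dots,\rho_n)$ be a locally Lipschitz partition of unity with $\supp\rho_k\subset U_k$ and with $|d\rho_k|$ bounded. Ideal boundary conditions $\sD(U_I)$, $I\subset\{1,\dots,n\}$, are called \emph{compatible} if
\begin{itemize}
\item they are preserved by smooth functions of $\rho$;
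\item restriction maps $\sD(U_I)$ into $\sD(U_{I\cup\{k\}})$;
\item multiplication by $\rho_k$, followed by extension by zero, maps $\sD(U_{I\cup\{k\}})$ into $\sD(U_I)$.
\end{itemize}
The maximal ideal boundary conditions are always compatible.

Put $C_p=\bigoplus_{|I|=p}\sD(U_I)$ and let $\delta$ be the \v Cech differential. Through $\rho$, these are complexes over the standard simplex $Z\subset\R^n$. The usual contraction $(h\omega)_{i_1\dots i_{p-1}}=\sum_k\rho_k\,\omega_{ki_1\dots i_{p-1}}$ shows that they form a split sequence $\bC$. Its spectral sequence $\cE$ is the augmented Mayer--Vietoris spectral sequence.

\begin{theorem}\label{t:MV}
If the complexes $\sD(U_I)$ are compatible and summable, then
\[
\sum_I(-1)^{|I|}\log T_t(U_I)+\log\tau(\cE)=O(t^\infty).
\]
\end{theorem}

By Lemma \ref{l:zeta} this implies Theorem \ref{t:B}.

\begin{proof}
For $J\subset\{1,\dots,n\}$ replace $U_k$ by $X$ for all $k\in J$, and keep $\rho$. The complexes $I\mapsto\sD(U_{I\setminus J})$ are compatible for the new cover. They define a sequence $\bC^J$ of type (S), with defect $\df_t^J=\mu_t^J(Z)$. We have to show that $\df_t^\emptyset=O(t^\infty)$.

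Suppose first that $J$ contains an index $k$. Then the terms for $I$ and $I\cup\{k\}$ cancel in the alternating sum in \eqref{eq:defect}. Moreover $(E_1,d_1)$ is isometric to the mapping cone of the identity of a finite-dimensional complex. If $\square$ denotes the Laplacian of that complex, the cone has Laplacian $1+\square$ on both copies. So it is acyclic, and the logarithm of its torsion is $\frac12\Str\log(1+\square)=0$. Thus $\df_t^J=0$ for $J\ne\emptyset$.

Now partition $Z$ into Borel sets $\Omega_k\subset\{z_k\ge1/n\}$. For $k\notin J$ the sequences $\bC^J$ and $\bC^{J\cup\{k\}}$ agree over $\{z_k>0\}$. Indeed $\{\rho_k>0\}\subset U_k$, and an element of a domain with compact support in $\{z_k>0\}$ is $\rho_k$ times another element of that domain, so compatibility applies. By Theorem \ref{t:main}(2) the terms of $\sum_J(-1)^{|J|}\mu_t^J(\Omega_k)$ cancel in pairs up to $O(t^\infty)$. Summing over $k$ gives
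\[
\df_t^\emptyset=\sum_J(-1)^{|J|}\df_t^J=O(t^\infty).\qedhere
\]
\end{proof}

\section{A Cheeger--M\"uller theorem for pseudomanifolds}\label{s:CM}

\subsection{Standing assumptions}
Let $K$ be a closed pseudomanifold of dimension $m\ge1$. That is, $K$ is a finite simplicial complex in which every simplex is a face of an $m$-simplex and every $(m-1)$-simplex is a face of exactly two. Let $K^j$ denote the $j$-skeleton and put $X=|K|\setminus|K^{m-2}|$. Making all simplices regular with unit edges turns $X$ into a flat Riemannian manifold. Let $g$ be any measurable metric uniformly equivalent to this one. Let $F$ be a flat bundle over $|K|$ with a continuous Hermitian metric. We use the maximal ideal boundary condition on all open subsets of $X$.

For a simplex $\sigma$, regarded as a set of vertices, let $\St_\sigma\subset|K|$ be its open star and put $U_\sigma=\St_\sigma\cap X$. We allow $\sigma=\emptyset$, with $\St_\emptyset=|K|$. The sets $U_v$, with $v$ a vertex, cover $X$, and their nonempty intersections are the $U_\sigma$. If $x_v$ are the barycentric coordinates, then normalizing the functions $\max(x_v-\frac1{m+2},0)$ gives a Lipschitz partition of unity $(\rho_v)$ subordinate to this cover.

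\subsection{Summability}
The following lemma uses Cheeger's separation of variables \cite{Che80}. For general results of this kind on stratified spaces see \cite{ALC17}.

\begin{lemma}\label{l:cone}
The complexes $\sD_{\max}(X;F)$ and $\sD_{\max}(U_\sigma;F)$ are summable.
\end{lemma}

\begin{proof}
We argue by induction on $m$. For $m=1$ we have circles and intervals. Let $m\ge2$ and $\sigma\ne\emptyset$. The boundary $L=\partial\sigma*\operatorname{lk}\sigma$ of the star is a closed pseudomanifold of dimension $m-1$. Let $L^\circ$ be its regular part. Radial coordinates from the barycentre of $\sigma$ give a bi-Lipschitz map from the cone
\[
\bigl((0,1)\times L^\circ,\ dr^2+r^2g_L\bigr)
\]
onto the complement in $U_\sigma$ of a polyhedron of codimension at least two. Removing such a polyhedron does not change $\sD_{\max}$, as one sees with logarithmic cut-off functions. The bundle $F$ is trivial over the closed star. So it suffices to treat this cone with trivial coefficients.

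By induction $\sD_{\max}(L^\circ)$ is summable. It is thus an orthogonal sum of finitely many complexes $\C\eta$ with $\eta$ harmonic, and of complexes $\C\eta\to\C\eta'$ with unit vectors $\eta,\eta'$ and $d\eta=\mu\eta'$, $\mu>0$. Moreover $\sum_\mu(1+\mu^2)^{-q}<\infty$ for some $q$.

The maximal complex of the cone is the orthogonal sum of the corresponding maximal complexes of ordinary differential operators. Indeed, $\eta$ and $\eta'$ lie in the domain of $d_{\max}^*=d^t_{\min}$, so their products with functions or $1$-forms of compact support in $(0,1)$ are admissible test forms. This shows that the components of a form in the maximal domain satisfy the expected equations. The converse inclusion follows from the Leibniz rule and the closedness of $d_{\max}$.

Let $\eta$ have degree $j$, put $a=m-1-2j$, and let $\|\cdot\|_a$ be the norm of $L^2((0,1),r^adr)$. In this space $f\mapsto f'$ has the right inverse $\int_0^r$ if $a\le0$, and $-\int_r^1$ if $a\ge0$. After conjugation by $r^{a/2}$ its kernel is bounded by $1$, so it is Hilbert--Schmidt. Hence the eigenvalues $\nu_l(a)$ of the form $\|f'\|_a^2$, taken on its maximal domain, satisfy $\sum_l(1+\nu_l(a))^{-1}<\infty$. This settles the harmonic summands. Their cohomology is spanned by $\eta$ if $j<m/2$, and it vanishes otherwise.

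The summand belonging to $\mu>0$ is
\[
f\eta\mapsto f'\,dr\wedge\eta+\mu f\eta',\qquad f_1\,dr\wedge\eta+f_2\eta'\mapsto(f_2'-\mu f_1)\,dr\wedge\eta' .
\]
It is exact in the middle, since a closed form there is the differential of $\mu^{-1}f_2\eta$. In the lowest degree the quadratic form of the Laplacian is
\[
\|f'\|_a^2+\mu^2\|f/r\|_a^2\ge\|f'\|_a^2+\mu^2\|f\|_a^2 .
\]
In the top degree write a form as $r^{2-a}f\,dr\wedge\eta'$. Then its norm is $\|f\|_{2-a}$, and the quadratic form is a restriction of the same expression with $2-a$ in place of $a$. So the $l$-th eigenvalues in these two degrees are at least $\mu^2+\nu_l(a)$ and $\mu^2+\nu_l(2-a)$. The spectrum in the middle degree is the union of the spectra in the other two. Only finitely many values of $a$ occur, and
\[
\sum_{\mu,l}(1+\mu^2+\nu_l)^{-q-1}\le\sum_\mu(1+\mu^2)^{-q}\sum_l(1+\nu_l)^{-1}<\infty .
\]
Thus $\sD_{\max}(U_\sigma)$ is summable.

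Finally, $\rho_v$ maps the domain of $\DD$ on $X$ continuously into that on $U_v$. Since $\sum_v\rho_v=1$, the complex $\sD_{\max}(X;F)$ is summable.
\end{proof}

The proof also shows that the cohomology of the cone is represented by forms independent of $r$. It is therefore unchanged when the cone is shrunk.

\subsection{The intersection torsion}
We stratify $|K|$ by its skeleta and use the lower middle perversity $\bar m(k)=\lfloor k/2\rfloor-1$. A $j$-simplex $s$ of the barycentric subdivision is a flag $\sigma_0<\dots<\sigma_j$ of nonempty simplices of $K$. It is \emph{allowable} if, for $2\le k\le m$, the set $s\cap|K^{m-k}|$ is empty or has dimension at most $j-k+\bar m(k)$.

Let $K_\sigma$ be the subcomplex of flags with $\sigma\subset\sigma_0$. This is the dual cone of $\sigma$, and $K_\emptyset$ is the whole barycentric subdivision. Let $IC_j(K_\sigma)$ be the space of chains in $K_\sigma$ with coefficients in $F^*$ which, together with their boundaries, involve only allowable simplices. We declare different simplices orthogonal and measure the coefficient of $s$ by the metric at the barycentre of $\sigma_0$. The dual complex $IC^\bullet(K_\sigma)$ is then a finite-dimensional Hilbert complex.

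Deleting the first vertex of an allowable simplex gives an allowable simplex, because every nonempty intersection with a skeleton loses a vertex. So all non-allowable codimension one faces of an allowable $s$ have the same first vertex as $s$. The condition on the boundary of a chain therefore splits according to first vertices, and we obtain an orthogonal decomposition
\begin{equation}\label{eq:IC}
IC_j(K_\sigma)=\bigoplus_{\sigma_0\supset\sigma}IC_j^{\sigma_0},
\end{equation}
where $IC_j^{\sigma_0}$ consists of the intersection chains all of whose flags begin with $\sigma_0$.

We use two known results.
\begin{enumerate}
\item[(i)] Let $\mathcal A$ be the complex of fine sheaves on $|K|$ of $F$-valued forms which are locally square integrable together with their differentials. Let $\mathcal I$ be the complex of flabby sheaves which assigns to an open set the dual of its complex of compactly supported PL intersection chains of perversity $\bar m$ with coefficients in $F^*$. Then the de Rham isomorphism over $X$ extends uniquely to an isomorphism $\mathcal A\cong\mathcal I$ in the derived category. This is the sheaf form of Cheeger's de Rham theorem \cite{Che80,Nag86}: both complexes satisfy the axioms of \cite{GoMa83}, with stalk cohomology in codimension $k$ equal to that of the link in degrees less than $k/2$ and zero otherwise. The twisted statement follows from the untwisted one by tensoring with $F$.
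\item[(ii)] Simplicial intersection chains compute intersection homology when the closed strata are full subcomplexes, as they are after a barycentric subdivision. Intersection homology is invariant under stratum preserving homotopy equivalences. See \cite[Secs.~3.3, 4.1, 5.4]{Fri20}.
\end{enumerate}

By (i), $\mathcal A$ and $\mathcal I$ map quasi-isomorphically to a common injective resolution $\mathcal J$. This gives maps
\begin{equation}\label{eq:zigzag}
\sD_{\max}(U_\sigma;F)\to\mathcal A(\St_\sigma)\to\mathcal J(\St_\sigma)\leftarrow\mathcal I(\St_\sigma)\to IC^\bullet(K_\sigma),
\end{equation}
which commute with restriction from $\sigma$ to a larger simplex.

All four are quasi-isomorphisms. For the middle two this holds because the sheaves are acyclic. The first map is the identity for $\sigma=\emptyset$. For $\sigma\neq\emptyset$ both of its terms compute the stalk cohomology at the barycentre, the source by the remark after Lemma \ref{l:cone} and the target by (i) and (ii). For the last map we use (ii) and the fact that $\St_\sigma$ deformation retracts onto $|K_\sigma|$ preserving strata: raise the coordinates $x_v$, $v\in\sigma$, linearly to $\max_wx_w$ and normalize.

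Let $R_\sigma$ be the isomorphism in cohomology induced by \eqref{eq:zigzag}. The \emph{intersection torsion}, with the cohomology normed by harmonic forms as usual, is
\[
\log\tau(U_\sigma;F)=\log\tau\bigl(IC^\bullet(K_\sigma)\bigr)-\log\Det_sR_\sigma .
\]
For $\sigma=\emptyset$ this defines $\tau(X;F)$. For unitary $F$ one could instead use integral bases of the untwisted summands in \eqref{eq:IC}, in the spirit of \cite{Dar87}. This would change $\log\tau(X;F)$ by $\rk F$ times a constant, and so would not affect Theorem \ref{t:C}.

\subsection{The comparison formula}

\begin{theorem}\label{t:CM}
For every flat bundle $F$ over $|K|$,
\[
\log T_t(X;F)-\log\tau(X;F)=\sum_{\sigma\ne\emptyset}(-1)^{\dim\sigma}\bigl(\log T_t(U_\sigma;F)-\log\tau(U_\sigma;F)\bigr)+O(t^\infty).
\]
If the metric on $F$ is parallel, each summand on the right is $\rk F$ times its value for the trivial line bundle.
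\end{theorem}

\begin{proof}
Consider the finite-dimensional double complex $\bigoplus_\sigma IC^\bullet(K_\sigma)$, including $\sigma=\emptyset$, with the \v Cech differential. By \eqref{eq:IC} each of its rows is an orthogonal sum of copies of the complexes $\Lambda^\bullet\C^n$, $n=|\sigma_0|\ge1$, whose differential is exterior multiplication by $(1,\dots,1)$. Such a complex is acyclic, and the logarithm of its torsion is $\frac12\log n\sum_p(-1)^p\binom{n-1}p=0$. Applying Lemma \ref{l:ss}(2) to both filtrations of the double complex, we get
\[
\sum_\sigma(-1)^{|\sigma|}\log\tau\bigl(IC^\bullet(K_\sigma)\bigr)+\log\tau(\cE^{\rm comb})=0,
\]
where $\cE^{\rm comb}$ is the combinatorial augmented Mayer--Vietoris spectral sequence.

The maps \eqref{eq:zigzag} induce an isomorphism from the analytic spectral sequence $\cE$ to $\cE^{\rm comb}$, which is $\bigoplus_\sigma R_\sigma$ on the first page. By Lemma \ref{l:ss}(1),
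\[
\log\tau(\cE)=\log\tau(\cE^{\rm comb})+\sum_\sigma(-1)^{|\sigma|}\log\Det_sR_\sigma=-\sum_\sigma(-1)^{|\sigma|}\log\tau(U_\sigma;F).
\]
By Lemma \ref{l:cone}, Theorem \ref{t:MV} applies to the cover by stars. Inserting the last formula, and using $|\sigma|=\dim\sigma+1$, proves the first assertion. The second holds because a unitary flat bundle over the contractible set $\St_\sigma$ has a parallel orthonormal frame.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:C}]
For a unitary flat bundle $F$, Theorem \ref{t:CM} gives
\[
\log T_t(X;F)-\rk F\cdot\log T_t(X;\C)=\log\tau(X;F)-\rk F\cdot\log\tau(X;\C)+O(t^\infty).
\]
Subtract these identities for $F_1$ and $F_2$ and apply Lemma \ref{l:zeta}.
\end{proof}

The last display shows in addition that, if the analytic torsion of $X$ exists for the trivial bundle, then it exists for every unitary flat bundle $F$ over $|K|$. In that case $\log(T/\tau)(X;F)=\rk F\cdot\log(T/\tau)(X;\C)$.

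\begin{thebibliography}{BrMa13}

\bibitem[ALC17]{ALC17} J.~A. \'Alvarez L\'opez and M.~Calaza, \emph{Witten's perturbation on strata}, Asian J. Math. \textbf{21} (2017), 47--125.

\bibitem[ARS22]{ARS22} P.~Albin, F.~Rochon, and D.~Sher, \emph{A Cheeger--M\"uller theorem for manifolds with wedge singularities}, Anal. PDE \textbf{15} (2022). arXiv:1807.02178.

\bibitem[BFK01]{BFK01} D.~Burghelea, L.~Friedlander, and T.~Kappeler, \emph{Relative torsion}, Commun. Contemp. Math. \textbf{3} (2001), 15--85.

\bibitem[BGS88]{BGS88} J.-M. Bismut, H.~Gillet, and C.~Soul\'e, \emph{Analytic torsion and holomorphic determinant bundles. I--III}, Comm. Math. Phys. \textbf{115} (1988).

\bibitem[BrLe92]{BrLe92} J.~Br\"uning and M.~Lesch, \emph{Hilbert complexes}, J. Funct. Anal. \textbf{108} (1992), 88--132.

\bibitem[BrMa06]{BrMa06} J.~Br\"uning and X.~Ma, \emph{An anomaly formula for Ray--Singer metrics on manifolds with boundary}, Geom. Funct. Anal. \textbf{16} (2006), 767--837.

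\bibitem[BrMa13]{BrMa13} J.~Br\"uning and X.~Ma, \emph{On the gluing formula for the analytic torsion}, Math. Z. \textbf{273} (2013), 1085--1117.

\bibitem[Car02]{Car02} G.~Carron, \emph{D\'eterminant relatif et la fonction Xi}, Amer. J. Math. \textbf{124} (2002), 307--352.

\bibitem[CGT82]{CGT82} J.~Cheeger, M.~Gromov, and M.~Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. \textbf{17} (1982), 15--53.

\bibitem[Che79]{Che79} J.~Cheeger, \emph{Analytic torsion and the heat equation}, Ann. of Math. (2) \textbf{109} (1979), 259--322.

\bibitem[Che80]{Che80} J.~Cheeger, \emph{On the Hodge theory of Riemannian pseudomanifolds}, Proc. Sympos. Pure Math. \textbf{36} (1980), 91--146.

\bibitem[Dar87]{Dar87} A.~Dar, \emph{Intersection $R$-torsion and analytic torsion for pseudomanifolds}, Math. Z. \textbf{194} (1987), 193--216.

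\bibitem[Far95]{Far95} M.~Farber, \emph{Singularities of the analytic torsion}, J. Differential Geom. \textbf{41} (1995), 528--572.

\bibitem[Fre92]{Fre92} D.~S. Freed, \emph{Reidemeister torsion, spectral sequences, and Brieskorn spheres}, J. Reine Angew. Math. \textbf{429} (1992), 75--89.

\bibitem[Fri20]{Fri20} G.~Friedman, \emph{Singular intersection homology}, Cambridge University Press, 2020.

\bibitem[GoMa83]{GoMa83} M.~Goresky and R.~MacPherson, \emph{Intersection homology. II}, Invent. Math. \textbf{72} (1983), 77--129.

\bibitem[HaSp20]{HaSp20} L.~Hartmann and M.~Spreafico, \emph{Intersection torsion and analytic torsion of spaces with conical singularities}, arXiv:2001.07801.

\bibitem[HaVe23]{HaVe23} L.~Hartmann and B.~Vertman, \emph{Cheeger--M\"uller theorem for a wedge singularity along an embedded submanifold}, arXiv:2304.09650.

\bibitem[Les13]{Les13} M.~Lesch, \emph{A gluing formula for the analytic torsion on singular spaces}, Anal. PDE \textbf{6} (2013), 221--256. arXiv:1203.2793.

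\bibitem[Lud20]{Lud20} U.~Ludwig, \emph{An extension of a theorem by Cheeger and M\"uller to spaces with isolated conical singularities}, Duke Math. J. \textbf{169} (2020), 2501--2570.

\bibitem[LyVe24]{LyVe24} J.~O. Lye and B.~Vertman, \emph{Analytic torsion for fibred boundary metrics and conic degeneration}, arXiv:2403.04402.

\bibitem[Mic26]{Mic26} R.~Mickler, \emph{A Cheeger--M\"uller theorem for flat superconnections}, arXiv:2611.11773.

\bibitem[M\"ul78]{Mul78} W.~M\"uller, \emph{Analytic torsion and $R$-torsion of Riemannian manifolds}, Adv. in Math. \textbf{28} (1978), 233--305.

\bibitem[Nag86]{Nag86} M.~Nagase, \emph{Sheaf theoretic $L^2$-cohomology}, Adv. Stud. Pure Math. \textbf{8} (1986), 273--279.

\bibitem[Pfa13]{Pfa13} J.~Pfaff, \emph{A gluing formula for the analytic torsion on hyperbolic manifolds with cusps}, arXiv:1312.6384.

\bibitem[Ver14]{Ver14} B.~Vertman, \emph{Cheeger--M\"uller theorem on manifolds with cusps}, arXiv:1411.0615.

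\bibitem[Vis95]{Vis95} S.~M. Vishik, \emph{Generalized Ray--Singer conjecture. I. A manifold with a smooth boundary}, Comm. Math. Phys. \textbf{167} (1995), 1--102.

\end{thebibliography}
\end{document}
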